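\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Af}{\mathbb{A}_f^\ell}
\newcommand{\Zl}{\ZZ_{(\ell)}}
\newcommand{\OK}{\mathcal{O}_K}
\newcommand{\OF}{\mathcal{O}_F}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\frakD}{\mathfrak{D}}
\newcommand{\frakH}{\mathfrak{H}}
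\newcommand{\frakp}{\mathfrak{p}}
\newcommand{\frakt}{\mathfrak{t}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\DR}{\mathrm{DR}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title[Integral Hodge classes on CM abelian varieties]{Serre's Tensor Construction and Integral Hodge Classes on CM Abelian Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the integral Hodge conjecture in every codimension for a complex CM abelian variety, after inverting $6$ and the discriminant of the centre of its endomorphism ring. As an application we obtain the integral Tate conjecture for all abelian varieties over $\ol\FF_p$, away from $p$ and the same primes. The basic cycles are images of compact Picard modular surfaces. We show that the one-forms on these surfaces coming from theta functions of tensor products are integral after division by a CM period, and that suitable cup products of them are $\ell$-adic units. The second assertion rests on a new non-vanishing theorem: a non-zero mod $\ell$ Hilbert modular form of parallel weight at most $\ell-2$ cannot vanish on a Hecke orbit, ordinary or not.
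\end{abstract}
\maketitle

\section*{Introduction}

Let $A$ be a complex abelian variety. An \emph{integral Hodge class} on $A$ is an element of $H^{2m}(A,\ZZ)$ of type $(m,m)$. The integral Hodge conjecture asks whether the group of such classes is generated by classes of subvarieties. For one-cycles this holds on products of Jacobians \cite{BGF}, but fails on a very general principally polarized abelian variety of dimension at least four \cite{EGFS}.

Suppose $A$ has complex multiplication. The main examples are products of Serre constructions $M\otimes_{\OK}B$, where $B$ has CM by the ring of integers of a CM field $K$. These Serre constructions are the points of the moduli spaces studied by Amir-Khosravi \cite{AK}. The \emph{rational} Hodge conjecture for $A$ was recently proved by OpenAI \cite{OA} (see also \cite{Mi26}). It follows that the integral conjecture holds away from finitely many primes. The proof obtains a non-zero period by an archimedean approximation, and does not say what these primes are. We show that they can be read off from the endomorphism ring. For an abelian variety $A$ over an algebraically closed field, let $\Delta_A$ be the discriminant of the centre of $\End(A)$.\\

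\textbf{Theorem A.} \textit{Let $A$ be a complex CM abelian variety. Every integral Hodge class, of any codimension and on any power of $A$, is a $\ZZ[1/6\Delta_A]$-linear combination of classes of subvarieties.}\\

This is proved as Theorem \ref{hodge}. If $A$ has CM by an order in a CM algebra, each prime factor of $\Delta_A$ divides the discriminant of that order. Thus no factorials of the dimension, class numbers or special values of $L$-functions have to be inverted.

Milne \cite{Mi99} showed that the Hodge conjecture for CM abelian varieties implies the Tate conjecture for abelian varieties over finite fields. We obtain the following integral form (Theorem \ref{tate}).\\

\textbf{Theorem B.} \textit{Let $A$ be an abelian variety over $\ol\FF_p$, and $\ell$ a prime not dividing $6p\Delta_A$. For every $m$, each class in $H^{2m}(A,\ZZ_\ell(m))$ fixed by a power of Frobenius is a $\ZZ_\ell$-linear combination of classes of subvarieties.}\\

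For one-cycles, Schoen \cite{Sch} proved such a statement on all smooth projective varieties, assuming the Tate conjecture for divisors on surfaces.

The outline of our construction is taken from \cite{OA}. Following Hazama \cite{Ha}, one reduces to a class on a product of four CM abelian varieties. This class is tested against a compact Picard modular surface, whose Albanese variety is known by work of Liu \cite{Liu}. The test is the integral of a product of four theta one-forms, and it is studied by splitting one hermitian plane into lines in two ways. We have to make this integral an $\ell$-adic unit, and this takes two new ingredients.

The first is an integrality theorem (Theorem \ref{integral}). We realize the one-forms as gradients of algebraic theta functions on a tensor product $V\otimes B$, where the hermitian module $V$ is indefinite at one place. After division by an explicit CM period, they have $\ell$-integral periods.

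The second ingredient replaces the approximation argument. Let $F$ be the maximal totally real subfield of $K$, which we assume satisfies the harmless condition (K) of \S1.\\

\textbf{Theorem C.} \textit{Let $f$ be a Hilbert modular form over $F$ of level prime to $\ell$ and parallel weight $k$, with $1\le k\le \ell-2$. On the prime-to-$\ell$ Hecke orbit of any CM point, the largest $\ell$-adic absolute value of $f$ equals the largest $\ell$-adic absolute value of its Fourier coefficients.}\\

Theorem \ref{orbit} contains the precise statement, together with a version for unitary groups in two variables. For points with ordinary reduction it follows in every weight from Chai's density theorem \cite{Ch}, and density statements of this kind underlie Hida's work \cite{Hi}. We have no control over the reduction of our CM points, and their orbits may even be finite modulo $\ell$. The forms we need have weight $3$, which accounts for the $6$ in Theorem A.

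With these tools we start from two special curves with intersection number one. We pass from there to a CM value of the Kudla--Millson generating series, and then from one splitting of the plane to the other, without losing a factor of $\ell$ at either step.

\section{CM Abelian Varieties}

In this section we compare Betti and de Rham integrality for classes coming from CM abelian varieties. Then we reduce Theorem A to a statement about four CM types.

\subsection{Conventions}
Fix a prime $\ell\ge5$ and a Galois CM field $K\subset\CC$. Let $G=\Gal(K/\QQ)$, let $c\in G$ be complex conjugation, and let $F$ be its fixed field, of degree $d$. We assume:
\begin{itemize}
\item[(K)] $d\geq 3$, and $\ell$ is unramified in $K$, splits in an imaginary quadratic subfield of $K$, and has even residue degree $n$ in $F$.
\end{itemize}
Any CM field unramified at $\ell$ lies in such a $K$: adjoin suitable quadratic fields to its Galois closure. Put $O=\OK\otimes\Zl$.

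Choose an isomorphism $\CC\simeq\ol\QQ_\ell$ under which the transcendental number $\pi$ is a unit. Let $|\cdot|_\ell$ be the resulting absolute value on $\CC$, and $\Lambda\subset\CC$ its valuation ring. We write $x\sim y$ if $|x|_\ell=|y|_\ell$. Since $2\pi i\sim1$, powers of $2\pi i$ can be ignored. Every prime of $K$ above $\ell$ is induced by such a choice, and composing with complex conjugation gives another choice. An \emph{unramified model} of a complex variety is a smooth projective model over the integers of a finite unramified extension of $\QQ_\ell$.

For a CM type $\Psi\subset G$ let $\ol\Psi=c\Psi$ and $B_\Psi=\CC^\Psi/\OK$. Each $\sigma\in G$ defines a class $e_{\Psi,\sigma}\in H^1(B_\Psi,\OK)=\Hom(\OK,\OK)$, which is holomorphic exactly when $\sigma\in\Psi$. These classes form a basis of $H^1(B_\Psi,\Lambda)$. Put $e_\Psi=e_{\Psi,1}$. The map $\sigma$ induces an isomorphism $B_\Psi\to B_{\Psi\sigma^{-1}}$, under which $e_{\Psi\sigma^{-1}}$ pulls back to $e_{\Psi,\sigma}$.

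The variety $B_\Psi$ has an $\OK$-linear polarization of degree prime to $\ell$. The moduli space of such objects is proper and \'etale at $\ell$ (\cite[\S5]{Ko}; compare \cite[\S3]{AK}), so $B_\Psi$ has an unramified model. Choose $P(\Psi)\in\CC^\times$ such that $P(\Psi)e_\Psi$ generates an eigenline of $\OK$ in $H^1_\DR$ of the model over $\Lambda$. For a CM type $\Phi$ put
\[
\Omega_\Phi=\prod_{\tau\in\Phi}P(\Phi\tau^{-1}).
\]
Then $\Omega_\Phi\bigwedge_{\tau\in\Phi}e_{\Phi,\tau}$ is a N\'eron differential of $B_\Phi$. Since $B_\Phi$ is its own complex conjugate, $\ol{\Omega}_\Phi$ plays the same role for the conjugate choice of $\Lambda$.

\subsection{Homomorphisms}
For a connected smooth projective variety $X$, let $H^1(X)_\Psi\subset H^1(X,\CC)$ be the span of the pullbacks of $e_\Psi$ under morphisms $X\to B_\Psi$.

\begin{lemma}\label{hom}
Let $\alpha\in H^1(X)_\Psi$.
\begin{enumerate}
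\item[(a)] If $\alpha\in H^1(X,\Lambda)$, then $\alpha$ is a $\Lambda$-linear combination of pullbacks of $e_\Psi$.
\item[(b)] If $X$ has an unramified model $\calX$ and $P(\Psi)\alpha\in H^1_\DR(\calX_\Lambda)$, then $\alpha\in H^1(X,\Lambda)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A$ be the Albanese variety of $X$. Using an idempotent of $K\otimes\CC$, we find $u\in\Hom(A,B_\Psi)\otimes\CC$ with $u^*e_\Psi=\alpha$ and $u^*e_{\Psi,\sigma}=0$ for $\sigma\ne1$. In both cases it suffices to show that $u\in\Hom(A,B_\Psi)\otimes\Lambda$. In (a) this holds because $\Hom(A,B_\Psi)$ is saturated in $\Hom(H^1(B_\Psi,\ZZ),H^1(A,\ZZ))$.

In (b), $A$ has good reduction, and the Albanese map extends to the models over $\breve\ZZ_\ell=W(\ol\FF_\ell)$. It is an isomorphism on $H^1(-,\ZZ_\ell)$. Hence it is an isomorphism on $H^1_\DR$ of the models, by the integral comparison theorem in degrees at most $\ell-2$ \cite{FM}. So $u$ preserves the de Rham lattices. It remains to show that the members $u_i$ of a basis of $\Hom(A,B_\Psi)$ induce $\ol\FF_\ell$-linearly independent maps on $H^1_\DR/\ell$.

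Take a shortest relation $\sum c_iu_i^*=0$, with some $c_i=1$. The $u_i^*$ commute with the crystalline Frobenius $\varphi$ and with $\varphi/\ell$ on $\Fil^1$, and the images of these two maps span $H^1_\DR$. Therefore $\sum c_i^\ell u_i^*=0$, and all $c_i$ lie in $\FF_\ell$. We obtain a homomorphism $u'$, not divisible by $\ell$, such that $u'/\ell$ is a map of Dieudonn\'e modules respecting the Hodge filtrations. By Grothendieck--Messing theory $u'$ kills the $\ell$-torsion, which is a contradiction.
\end{proof}

\subsection{Balanced families}
For a family $S=(\Psi_1,\dots,\Psi_{2m})$ of CM types, put $B_S=\prod B_{\Psi_i}$ and $e_S=e_{\Psi_1}\otimes\dots\otimes e_{\Psi_{2m}}\in H^{2m}(B_S,\OK)$. We call $S$ \emph{balanced} if every $\sigma\in G$ lies in exactly $m$ of the $\Psi_i$. Then all Galois conjugates of $e_S$ have type $(m,m)$, so $e_S$ is a $\Lambda$-linear combination of integral Hodge classes. We write $\ol S$ for the conjugate family, and $S+S'$ for concatenation.

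\begin{lemma}\label{periods}
If $S$ is balanced, then $\prod_iP(\Psi_i)\sim1$.
\end{lemma}

\begin{proof}
An integral Hodge class on an abelian variety with an unramified model lies in the de Rham cohomology of the model. Indeed, its \'etale and de Rham components correspond under the comparison isomorphism \cite{Bl}, and this isomorphism takes integral Galois-invariant tensors to integral tensors \cite[1.2.1, 1.4.3]{Ki}. Thus $e_S$ is de Rham integral, which means $|\prod P(\Psi_i)|_\ell\ge1$. The same holds for $\ol S$. Finally $P(\Psi)P(\ol\Psi)\sim1$, by the polarization of degree prime to $\ell$.
\end{proof}

\begin{defn}
A family $S$ is \textbf{algebraic} if $e_S$ is a $\Lambda$-linear combination of cycle classes. It is \textbf{contractible} if the integral of $e_S$ over some $\Lambda$-linear combination of cycles is a unit. A \textbf{square} is a family $(\Psi_1,\Psi_2,\ol\Psi_3,\ol\Psi_4)$ in which $\Psi_3$ differs from $\Psi_1$ at exactly one real place of $F$, $\Psi_4$ differs from $\Psi_1$ at exactly one other place, and $\Psi_2$ differs from $\Psi_1$ at exactly these two.
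\end{defn}

The next lemma is an integral form of the reductions in \cite{Ha} and \cite{OA}.

\begin{lemma}\label{reduction}
If all squares are contractible, then all balanced families are algebraic.
\end{lemma}

\begin{proof}
Sums of algebraic families are algebraic, and sums of contractible families are contractible. If $S+S'$ is algebraic and $S'$ is contractible, then $S$ is algebraic: intersect with the cycle on $B_{S'}$ and push forward.

By the Lefschetz $(1,1)$ theorem each $e_{\Psi,\sigma}\otimes e_{\ol\Psi,\sigma}$ is a $\Lambda$-linear combination of divisors. The product of these classes over all $\sigma$ generates the top cohomology. So a pair $(\Psi,\ol\Psi)$ is algebraic and contractible. If $S$ is a square then so is $\ol S$, and $S+\ol S$ is a sum of pairs. Hence squares are also algebraic.

Consider the free abelian group on CM types, modulo pairs and squares. Fix a type $\Psi_0$, and let $\delta_j=\Psi_j-\Psi_0$, where $\Psi_j$ differs from $\Psi_0$ at the $j$th place only. The relations show that the type differing from $\Psi_0$ at the set of places $J$ equals $\Psi_0+\sum_{j\in J}\delta_j$. In particular $2\Psi_0+\sum_j\delta_j=0$. An element $a\Psi_0+\sum b_j\delta_j$ is balanced only if $a=2b_j$ for all $j$, and then it is zero. So for balanced $S$ we have $S+S'=S''$ up to order, where $S'$ and $S''$ are sums of pairs and squares. Thus $S$ is algebraic.
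\end{proof}

\section{Modular Forms on Hecke Orbits}

In this section we prove Theorem C and its unitary analogue. The common zeros of the Hecke translates of a form are shown to include first a basic point, then the smallest Goren--Oort stratum, and then everything.

\subsection{The moduli spaces}
By a \emph{skew-hermitian module} we mean a free $O$-module $W$ of finite rank with a perfect skew-hermitian form. The trace of this form is a perfect alternating form over $\Zl$. Let $\frakD_W$ be the space of $K$-linear complex structures $y$ on $W_\RR$ for which it is a Riemann form. Each $y$ gives a polarized abelian variety $A_y$ up to prime-to-$\ell$ isogeny. We write $\omega_\tau=(\Lie A_y)_\tau^\vee$ for $\tau\in G$, and $\omega=\det(\Lie A_y)^\vee$. If $W$ has rank one, $\frakD_W$ is a point and $A_y=B_\Phi$ for some $\Phi$, called the \emph{type} of $W$. All types occur.

We consider two cases.
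\begin{itemize}
\item[(H)] $\sG_1$ is the restriction of scalars of $\SL_2$ from $\OF$, $\frakD=\frakH^d$, $A_y=\CC^d/(\OF+\OF y)$, and $\lambda=\omega$.
\item[(U)] $W$ has rank two and is indefinite at exactly two places, represented by $\tau_1,\tau_2\in G$. Here $\sG_1=\SU(W)$, $\frakD=\frakD_W$ and $\lambda=\omega_{\tau_1}\otimes\omega_{\tau_2}$. A basis of $\det W$ gives a $\sG_1$-equivariant isomorphism $\omega\simeq\lambda^2$.
\end{itemize}
At a CM point $y$ we define a norm $\|\cdot\|$ on $\omega_y$ by giving a N\'eron differential over $\Lambda$ norm one. This induces norms on the powers of $\lambda_y$. They are preserved by $\sG_1(\Zl)$, which acts through prime-to-$\ell$ isogenies.

\begin{thm}\label{orbit}
Let $1\le k\le\ell-2$. Let $f$ be a holomorphic section of $\lambda^k$ on $\frakD$, invariant under a congruence subgroup of $\sG_1$ of level prime to $\ell$. Then
\[
\max_{g\in\sG_1(\Zl)}\|f(gy)\|
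\]
exists and is independent of the CM point $y$. In case \textup{(H)} it is the maximum of $|\cdot|_\ell$ on the Fourier coefficients of $f$.
\end{thm}

Let $\sG\supset\sG_1$ be the group of similitudes with rational multiplier, and $\nu:\sG\to\sT=\sG/\sG_1$ the quotient map. The group $\sG$ satisfies the Hasse principle, and at a neat level prime to $\ell$ the PEL moduli problem is a smooth model of its Shimura variety \cite[\S\S5, 7, 8]{Ko}. The model is projective in case (U), since $d\ge3$. In case (H) it has a smooth toroidal compactification \cite{Ra}. Let $\calY$ be the component uniformized by $\frakD$. Its special fibre $Y$ over $\ol\FF_\ell$ is irreducible.

The determinants of the rank two eigenbundles of $H^1_\DR$ are trivial on $\calY$. In case (H) this follows from the polarization. In case (U) they are trivialized on the generic fibre by flat sections, and $Y$ is irreducible. It follows that $\|\cdot\|$ is a constant multiple of the norm defined by the line bundle $\lambda$ on $\calY$. The constant is $1$ in case (H).

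We may scale $f\neq0$ so that it is integral on $\calY$ with non-zero reduction $\ol f$. In case (H), the maximum of $|\cdot|_\ell$ on its coefficients is then $1$, by the $q$-expansion principle \cite{Ra}. The group $\sG_1(\Af)$ acts on the connected tower of prime-to-$\ell$ covers of $Y$. The common zero locus of all translates of $\ol f$ descends to a closed subset $\calZ\subset Y$, stable under the Hecke correspondences of $\sG_1(\Af)$. Since $\sG_1(\Zl)$ is dense in $\sG_1(\Af)$, the theorem follows once we show that $\calZ$ is empty.

\subsection{The strata}
Let $\calG$ be the universal $\ell$-divisible group in case (H). In case (U), let $\calG$ be its part at one of the two primes above $\ell$ of the quadratic field in (K); the other part is dual to $\calG$. At a point of $Y$, the covariant Dieudonn\'e module of $\calG$ is a sum $M=\bigoplus M_i$ of rank two $\breve\ZZ_\ell$-modules, indexed by the homomorphisms $\OF\to\ol\FF_\ell$. Let $\Sigma$ be the set of $i$ for which $\omega_i=(\Lie\calG)_i^\vee$ has rank one. Then $\lambda\simeq\bigotimes_{i\in\Sigma}\omega_i$.

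For a prime $\frakp\mid\ell$ of $F$, number the indices belonging to $\frakp$ by integers modulo $n$, so that the Verschiebung $\sV$ maps $M_{i+1}$ into $M_i$. The number of these indices that lie in $\Sigma$ is $n$ in case (H) and at most $2$ in case (U). So it is either even or equal to one.

Let $v_i$, for $i\in\ZZ$, be the class of the lattice $\sV^iM_i$ in the Bruhat--Tits tree of $N=M_0[1/\ell]$. The vertices $v_i$ and $v_{i+1}$ are adjacent if $i\in\Sigma$, and equal otherwise. Moreover $v_{i+n}=\sV^nv_i$. We call $(v_i)$ the \emph{walk} of the point at $\frakp$.

Let $i<j$ be consecutive elements of $\Sigma$, and put $a=j-i$. Dividing $\sV^a$ by the appropriate power of $\ell$ gives the partial Hasse invariant $\omega_j\to\omega_i^{\ell^a}$ \cite{GO,TX}. Its divisor $D_j$ is the locus where $v_i=v_{j+1}$. On $D_j$ the Hodge line at $j$ is the kernel of the divided Verschiebung, so that $\omega_j\simeq\omega_i^{-\ell^a}$ there. These kernels are horizontal, so by Grothendieck--Messing theory the $D_j$ are smooth and meet transversally. For $T\subset\Sigma$ put $Y_T=\bigcap_{j\in T}D_j$. Except for $T=\emptyset$ in case (H), the scheme $Y_T$ is projective and $\lambda$ is ample on it.

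\begin{lemma}\label{class}
In $\Pic(Y_T)\otimes\QQ$ we have $\lambda=\sum_{j\in\Sigma\setminus T}m_jD_j$, where $m_j\le 1/(\ell-1)$.
\end{lemma}

\begin{proof}
For consecutive $i<j$ we have $\omega_i=\ell^{-a}(\omega_j+D_j)$ if $j\notin T$, and $\omega_i=-\ell^{-a}\omega_j$ if $j\in T$. Solve this linear system by iteration, and sum over $i$. For each $j$ and each $r\ge1$, exactly one $i$ reaches $j$ after $r$ steps, and it contributes at most $\ell^{-r}$ to $m_j$.
\end{proof}

\subsection{Basic points}
For $x\in Y(\ol\FF_\ell)$ let $I$ be the reductive $\QQ$-group of its self-quasi-isogenies. Let $J$ be the $\QQ_\ell$-group of automorphisms of its isocrystal, with the additional structure. Let $I_1$ and $J_1$ be the kernels of $\nu$. The point is \emph{basic} if $N$ is isoclinic for every $\frakp$. In that case $I$ is an inner form of $\sG$ and $I_{\QQ_\ell}=J$ \cite[6.30]{RZ}. The first step follows an argument of Chai \cite{Ch}.

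\begin{lemma}\label{basic}
If $\calZ$ is non-empty, it contains a basic point.
\end{lemma}

\begin{proof}
Take $T$ maximal such that $\calZ'=\calZ\cap Y_T$ is non-empty. By Lemma \ref{class}, $\lambda$ is torsion on $\calZ'$. So $\calZ'$ is finite if $Y_T$ is projective. In the remaining case the total Hasse invariant has no zero on the closure of $\calZ'$ in the minimal compactification. As $\lambda$ is ample there, $\calZ'$ is again finite.

A point of $\calZ'$ therefore has finite Hecke orbit, so $I_1(\QQ)\backslash\sG_1(\Af)$ is compact. Let $q\neq\ell$ be a prime at which $\sG_1$ is split. Then $I_1(\QQ_q)$ is cocompact in $\sG_1(\QQ_q)$, so $I_1$ contains a Borel subgroup over $\QQ_q$ \cite[9.3]{BT}. Being reductive, it is the whole group. Hence $\dim J_1\ge\dim I_1=3d$, which forces every $N$ to be isoclinic.
\end{proof}

\begin{prop}\label{descent}
If $\calZ$ is non-empty, it meets $Y_\Sigma$.
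\end{prop}

\begin{proof}
Let $x\in\calZ$ be basic, with Dieudonn\'e module $M$. By weak approximation, $I_1(\QQ)$ is dense in $J_1(\QQ_\ell)$. So for $g\in J_1(\QQ_\ell)$, the point isogenous to $x$ with module $gM$ is a Hecke translate of $x$, and lies in $\calZ$.

A point lies in $Y_\Sigma$ when each of its walks is confined to one edge. We arrange this for one prime $\frakp$ at a time, staying in $\calZ$ and leaving the other walks unchanged. There is nothing to do if no index of $\frakp$ lies in $\Sigma$. If exactly one does, then $\sV^n$ moves every vertex an odd distance, and it has bounded orbits because $N$ is isoclinic. It therefore reverses an edge. The ends of this edge are the only vertices it moves a distance one, so the walk is already confined to it.

Otherwise the number of indices in $\Sigma$ is even and positive. Then $\sV^n$ has integral slope, so $N$ descends to an $F_\frakp$-space $N_0$ on which $\sV^n$ is a scalar. The factor of $J_1$ at $\frakp$ is $\SL(N_0)$. Fix a vertex $o$ defined over $F_\frakp$, and let $\rho\ge1$ be the greatest distance of the walk from $o$. The walk attains this distance along \emph{peaks} $v_{i+1}=\dots=v_j$, where $i<j$ are consecutive in $\Sigma$. At a peak, $v_i=v_{j+1}$ is the unique neighbour closer to $o$. List the peaks in one period as
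\[
i_1<j_1<i_2<j_2<\dots<i_s<j_s<i_{s+1}=i_1+n.
\]

Each peak may be replaced by any neighbour of $v_{i_r}$, that is, by any line in $M_{i_r}/\ell$. This defines a morphism
\[
(\PP^1)^s=\prod_r\PP(M_{i_r}/\ell)\longrightarrow Y .
\]
Explicitly, if $m_1,m_2$ is a basis of $M_{i_r}$, then over the chart with coordinate $t_r$ we replace $M_{i_r+1}$ by the span of $\sV^{-1}m_1+[t_r^\ell]\sV^{-1}m_2$ and $\ell\sV^{-1}m_2$. We obtain $M_{i_r+2},\dots,M_{j_r}$ by applying $\sV^{-1}$ or $\ell\sV^{-1}$. These modules form a nilpotent display with a quasi-isogeny to the constant one \cite{Zi}; compare the $\PP^1$-bundles of \cite{TX}. On the $r$th factor, $(\Lie\calG)_{i_r}$ is the tautological quotient, and $(\Lie\calG)_{j_r}$ is the $(j_r-i_r)$th Frobenius twist of the tautological line. The other components are constant. So the degree of $\lambda^k$ on this factor is
\begin{equation}\label{degree}
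k(\ell^{j_r-i_r}-1)<\ell^{\,i_{r+1}-i_r}.
\end{equation}

Since $s<\ell^n+1$, some rational direction at $o$ leads to no peak. So there is a basis $e_1,e_2$ of $N_0$, spanning $o$, in which the $r$th peak is $\langle e_1+c_re_2,\ell^\rho e_2\rangle$ with $c_r\in\breve\ZZ_\ell$. Replacing $c_r$ by $c_r+\ell^{\rho-1}[t]$ gives a neighbour of $v_{i_r}$. Because $\sV^{i_r}$ is semilinear, we may take $t_r=t^{\ell^{i_r}}$ as its coordinate. For $u\in\FF_{\ell^n}$, the element $e_1\mapsto e_1+\ell^{\rho-1}[u]e_2$, $e_2\mapsto e_2$ of $\SL(N_0)$ fixes all vertices of the walk except the peaks. By the first paragraph, the points
\[
(t_1,\dots,t_s)=(u^{\ell^{i_1}},\dots,u^{\ell^{i_s}}),\qquad u\in\FF_{\ell^n},
\]
map into $\calZ$.

The family lifts to the prime-to-$\ell$ tower. Any translate of $\ol f$ restricts to a polynomial in $t_1,\dots,t_s$ vanishing at these points, with degrees bounded by (\ref{degree}). Substitute $t_r=t_1^{\ell^{i_r-i_1}}$. By (\ref{degree}), distinct monomials become distinct powers of $t_1$, with exponents less than $\ell^n$. The result vanishes on $\FF_{\ell^n}$, so the polynomial is zero. Hence the whole family lies in $\calZ$.

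Now move to the point $t_1=\dots=t_s=\infty$. If $\rho\ge2$ this lowers $\rho$, and we repeat. If $\rho=1$ it replaces all the peaks by the same neighbour of $o$, and we are done.
\end{proof}

\begin{proof}[Proof of Theorem \ref{orbit}]
Suppose $\calZ\ne\emptyset$. We first check that $Y_\Sigma$ is a single $\sG_1(\Af)$-orbit, so that $Y_\Sigma\subset\calZ$ by Proposition \ref{descent}. Each walk of a point of $Y_\Sigma$ is a vertex or an edge stable under $\sV^n$. So these points are basic, and $J(\QQ_\ell)$ is transitive on the polarized Dieudonn\'e lattices with such walks. By uniformization of the basic locus \cite[6.30]{RZ}, any two points $x,x'$ of the connected tower above $Y_\Sigma$ satisfy $x'=xg$ for some $g\in\sG(\Af)$. As they lie on the same component, $\nu(g)$ is an element of $\sT(\Zl)$ with positive multiplier. By the Hasse principle for $I_1$ it equals $\nu(\gamma)$ for some $\gamma\in I(\QQ)$. Since $\nu(\Aut M)=\sT(\ZZ_\ell)$, weak approximation for $I_1$ lets us assume that $\gamma$ preserves $M$. Then $\gamma$ fixes $x$, and $\gamma^{-1}g\in\sG_1(\Af)$ carries $x$ to $x'$.

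Next we show by descending induction on $T$ that $\ol f$ vanishes on $Y_T$. Let $C$ be a projective component of $Y_T$ with $T\ne\Sigma$, and suppose $\ol f|_C\ne0$. By induction $\ol f$ vanishes on the reduced divisor $\sum_{j\notin T}D_j|_C$. By Lemma \ref{class}, a multiple of $\sum_{j\notin T}(km_j-1)D_j|_C$ is then linearly equivalent to an effective divisor. All the coefficients are negative, since $k<\ell-1$. So none of these $D_j$ meets $C$, and $\lambda$ is torsion on $C$. This contradicts ampleness, as $\dim C>0$.

In the remaining case, (H) with $T=\emptyset$, the form $\ol f$ is divisible by the total Hasse invariant. The quotient has negative parallel weight, so it is zero. Thus $\ol f=0$ in both cases, a contradiction.
\end{proof}

\section{Theta Functions of Tensor Products}

In this section we apply the tensor construction to a hermitian module that is indefinite at one place. The result is a family of abelian varieties over the complex ball. Its theta functions give differential forms on the ball, and we study their integrality.

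\subsection{Definitions}
Let $R\subset\Lambda$ be the ring generated over $\Zl$ by the roots of unity of order prime to $\ell$. It contains the square roots of all units of $\Zl$. Write $\ee(x)=e^{2\pi ix}$.

Let $H$ be a free $\Zl$-module of rank $2g$ with a perfect alternating form. A symplectic basis gives a coordinate $Z$ on the Siegel space of $H$, and coordinates $u\in\CC^g$ on the Lie algebra $\frakt$ of the corresponding abelian variety. For $a,b\in\Zl^g$ put
\begin{equation}\label{theta}
\vartheta_{a,b}=\exp\bigl(\tfrac\pi2\,{}^tu(\Im Z)^{-1}u\bigr)\sum_{x\in a+\ZZ^g}\ee\bigl(\tfrac12\,{}^txZx+{}^tx(u+b)\bigr)\,(du_1\cdots du_g)^{1/2}.
\end{equation}

\begin{defn}
The module of \textbf{integral theta functions} $\Theta(H)$ is the $R$-span of the $\vartheta_{a,b}$.
\end{defn}

Representatives for $(a,b)$ modulo $\ZZ^{2g}$ give a basis. By the theta transformation formula \cite{Ig}, $\Sp_{2g}(\ZZ)$ permutes this basis up to roots of unity of order prime to $\ell$. By finite Fourier inversion, $\Theta(H)$ consists of the series (\ref{theta}) with the sum replaced by $\sum_x\phi(x)\ee(\frac12{}^txZx+{}^txu)$. Here $\phi$ is a \emph{test function}, meaning an $R$-valued function on $N^{-1}\ZZ^g/N\ZZ^g$ for some $N$ prime to $\ell$.

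The second description is preserved by the Siegel parabolic of $\Sp_{2g}(\Zl)$. Together with $\Sp_{2g}(\ZZ)$, this parabolic generates $\Sp_{2g}(\Zl)$. So $\Theta(H)$ does not depend on the basis. Restriction to products identifies $\Theta(H\oplus H')$ with $\Theta(H)\otimes_R\Theta(H')$. If $H^-$ denotes $H$ with the opposite form, then $\Theta(H^-)=\ol{\Theta(H)}$.

\subsection{Theta forms}
Choose $\varepsilon\in\OF$ prime to $\ell$, positive at the given real place and negative at the others. Let $L=\OK^3$, with basis $x_1,x_2,x_3$ and hermitian form $h=\mathrm{diag}(1,1,-\varepsilon)$. Put $V=L\otimes\Zl$ and $V_\tau=V\otimes_{O,\tau}\CC$. Let $\BB$ be the ball of negative lines $z\subset V_1$. We also write $z$ for the tautological line bundle, so that $\Omega^1_\BB=(V_1/z)^\vee\otimes z$.

A \emph{level} is a subgroup of $\SU(L)$ with $\Gamma(N')\subset\Gamma\subset\Gamma(N)$, where $N\ge3$ and $\ell\nmid NN'$. Then $X_\Gamma=\Gamma\backslash\BB$ is a smooth projective surface.

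Let $W$ be a skew-hermitian module of rank $m$. Then $V\otimes W=V\otimes_OW$ is again skew-hermitian. Let $s_z$ be the involution of $V_\RR$ which is $-1$ on $z$ and $1$ on its orthogonal complement. The complex structures $s_z\otimes y$ define a map $\BB\times\frakD_W\to\frakD_{V\otimes W}$.

Suppose $(\Lie A_y)_c=0$. Then this map is holomorphic, and the Lie algebra has components
\[
\frakt_1=(V_1/z)\otimes W_1,\qquad \frakt_c=(z\otimes W_1)^\vee,\qquad \frakt_\tau=V_\tau\otimes(\Lie A_y)_\tau\quad(\tau\ne1,c),
\]
where $W_1=W\otimes_O\CC$. Bases of $\det V$ and $\det W$ over $O$ identify $(\det\frakt^\vee)^{1/2}$ with $z^m\otimes\omega^{3/2}$. This fixes the signs in the action of $\SU(V)$ on $\Theta(V\otimes W)$, and in case (U) also of $\SU(W)$. The two actions commute. They are the restrictions of the Weil representation, which splits over unitary groups \cite{Ku}, to the vectors that are spherical at $\ell$. In particular each element is fixed by congruence subgroups of level prime to $\ell$.

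Let $\vartheta\in\Theta(V\otimes W)$. If $m=1$, let $\theta(\vartheta)$ be the restriction to $\frakt_1$ of the gradient of $\vartheta$ at $u=0$. If $m=2$, let $\theta(\vartheta)$ be the restriction of its Hessian at $u=0$ to $\bigwedge^2(V_1/z)\otimes\bigwedge^2W_1\subset\mathrm{Sym}^2\,\frakt_1$. In both cases $\theta(\vartheta)$ is a section of $\Omega^m_\BB\otimes\omega^{3/2}$ on $\BB\times\frakD_W$, and $\theta$ is equivariant. If $W$ has rank one and type $\Phi$, we trivialize $\omega$ by $\bigwedge_{\tau\in\Phi}e_{\Phi,\tau}$ and regard $\theta(\vartheta)$ as a one-form.

\begin{lemma}\label{wedge}
The section $\theta(\vartheta)$ is holomorphic. If $W=W'\oplus W''$ is an orthogonal sum of modules of rank one, and $y$ is the corresponding point of $\frakD_W$, then $\theta(\vartheta'\otimes\vartheta'')(y)=\theta(\vartheta')\wedge\theta(\vartheta'')$ up to a fixed unit of $\Lambda$.
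\end{lemma}

\begin{proof}
The exponential factor in (\ref{theta}) does not affect the gradient. It changes the Hessian by a holomorphic multiple of the form $(\Im Z)^{-1}$. Now $\ol\partial(\Im Z)^{-1}$ is a constant times $(\Im Z)^{-1}d\ol Z(\Im Z)^{-1}$. Its value on $u,u'\in\frakt_1$ is the conjugate of the Kodaira--Spencer form $dZ$, evaluated on the hermitian duals of $u$ and $u'$. These duals lie in $\frakt_1^\vee$. Along $K$-linear deformations $dZ$ pairs $\frakt_1^\vee$ only with $\frakt_c^\vee$, so the value is zero. The second assertion is the product rule.
\end{proof}

Passing to a cover multiplies integrals by its degree, which may be divisible by $\ell$. The next lemma lets us avoid this. We call a level \emph{adapted} to $W$ if it preserves the $\ZZ$-span of some symplectic basis of $V\otimes W$. This holds for all levels contained in $\Gamma(N)$, if $N$ is prime to $\ell$ and sufficiently divisible.

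\begin{lemma}\label{traces}
Let $W'$ and $W''$ have rank one and types containing $1$, and let $\Gamma$ be adapted to both. Every $\Gamma$-invariant element of $\Theta(V\otimes W')\otimes\Theta(V\otimes W'')$ is an $R$-linear combination of traces
\[
\sum_{\gamma\in\Gamma/\Gamma'}\gamma(\vartheta'\otimes\vartheta''),
\]
where $\Gamma'\subset\Gamma$ is a level fixing both $\vartheta'$ and $\vartheta''$. The same holds with the second factor replaced by its conjugate.
\end{lemma}

\begin{proof}
The group $\Gamma$ permutes the basis of each factor up to roots of unity of order prime to $\ell$. So the invariants are spanned by the sums $\sum_{\gamma\in\Gamma/\Gamma_1}\gamma(\vartheta'\otimes\vartheta'')$, where $\vartheta',\vartheta''$ are basis elements such that the stabilizer $\Gamma_1$ of their two lines fixes $\vartheta'\otimes\vartheta''$. The subgroup $\Gamma'\subset\Gamma_1$ fixing $\vartheta'$ has index prime to $\ell$, and this index is a unit in $R$.
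\end{proof}

\subsection{Integrality}
Let $W$ have rank one and type $\Phi$, with $1\in\Phi$. Let $\vartheta\in\Theta(V\otimes W)$ be fixed by a level $\Gamma$, and put $X=X_\Gamma$.

We use the following theorem of Liu \cite[Theorem 1.1]{Liu}. The Albanese variety of the Shimura variety of $\mathrm U(V)$ is isogenous to a product of CM abelian varieties $A_\mu$, attached to conjugate symplectic Hecke characters $\mu$ of $K$ of weight one. The classes pulled back from the $\mu$-eigenline of $A_\mu$ make up the Weil representations with splitting character $\mu$ that occur in $H^1$. In our notation this gives
\begin{equation}\label{type}
\theta(\vartheta)\in H^1(X)_{\Phi^{-1}},\qquad\text{where }\Phi^{-1}=\{\tau^{-1}:\tau\in\Phi\}.
\end{equation}
Indeed, the action of $\mathrm U(V_\RR)$ on half-densities differs from its action on $z$ by $\prod_{\tau\in\Phi}\tau(\det)^{-1/2}$. So $\theta(\vartheta)$ is the restriction of an adelic theta series whose splitting character has weight one and CM type $\Phi$, up to conjugation. On the other hand, by the theory of complex multiplication the Hecke character of the line spanned by $e_\Psi$ has infinity type $\Psi^{-1}$. Hence $\theta(\vartheta)\in H^1(X)_\Psi$ with $\Psi^{-1}$ equal to $\Phi$ or $\ol\Phi$. As $\theta(\vartheta)$ is holomorphic we have $1\in\Psi$, which gives (\ref{type}). A direct determination of these CM types is also given in \cite{OA}.

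\begin{thm}\label{integral}
The classes $\Omega_\Phi^{-3/2}\theta(\vartheta)$ and $\Omega_\Phi^{-3/2}\,\ol{\theta(\vartheta)}$ lie in $H^1(X,\Lambda)$.
\end{thm}

\begin{proof}
The surface $X$ is a component of the PEL moduli space of $V\otimes W$ at a level prime to $\ell$. It therefore has an unramified model $\calX$, with irreducible geometric special fibre, carrying a universal abelian scheme $\calA$ \cite{Ko}. We again write $\frakt=\Lie\calA$. The polarization and the Kodaira--Spencer map give isomorphisms
\[
\Omega^1_\calX\simeq\frakt_1^\vee\otimes\frakt_c^\vee,\qquad \det\frakt^\vee\simeq(\frakt_c^\vee)^{2}\otimes\calN,\qquad\text{where }\calN=\bigotimes_{\tau\in\Phi}\det H^1_\DR(\calA)_\tau .
\]
On $\BB$ these are the identifications used to define $\theta$, up to units, once $\calN$ is trivialized by the flat section $b$ coming from a basis of $\det_O(V\otimes W)$.

The section $b$ trivializes $\calN$ on $X$. So $\kappa b$ generates $\calN$ on $\calX_\Lambda$ for some constant $\kappa$, which we compute at the point $z=\CC x_3$. There $\calA$ is prime-to-$\ell$ isogenous to $B_\Phi^2\times B_{\Phi'}$, where $\Phi'$ is $\Phi$ with $1$ replaced by $c$. Hence
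\[
\kappa\sim\Omega_\Phi^2\prod_{\tau\in\Phi}P(\Phi'\tau^{-1}).
\]
As multisets, $\Phi'\tau^{-1}+\ol\Phi\tau^{-1}=G-\{\tau^{-1}\}+\{c\tau^{-1}\}$. So these $2d$ types, for $\tau\in\Phi$, together with two copies of $\Phi^{-1}$, form a balanced family. Lemma \ref{periods} gives
\[
\kappa\sim\Omega_\Phi^3\,P(\Phi^{-1})^{-2}.
\]

The tensor square of the gradient of $\vartheta$ is a vector-valued Siegel modular form of level prime to $\ell$. Its Fourier coefficients lie in $R$, up to a power of $2\pi i$. By the $q$-expansion principle \cite[Ch. V]{FC} it is integral. Pulling back to a finite \'etale cover of $\calX_\Lambda$ and restricting to $\frakt_1$, we find that $\theta(\vartheta)^{\otimes2}\otimes b$ is an integral section of $(\Omega^1)^{\otimes2}\otimes\calN$. Therefore $P(\Phi^{-1})\Omega_\Phi^{-3/2}\theta(\vartheta)$ is a regular one-form on $\calX_\Lambda$. The first assertion now follows from (\ref{type}) and Lemma \ref{hom}(b). For the second, apply the first to the conjugate choice of $\Lambda$ and take complex conjugates.
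\end{proof}

\subsection{Special curves}
For $x\in V$ of totally positive norm, let $\BB_x\subset\BB$ be the disc of lines orthogonal to $x$. For a $\Gamma$-invariant test function $\phi$ on $V$ and totally positive $t\in F$, define a cycle on $X_\Gamma$ by
\[
C(t,\phi)=\sum_{x\in\Gamma\backslash V,\ h(x,x)=t}\phi(x)\,[\Gamma_x\backslash\BB_x].
\]
Represent $z$ by a vector of norm $-1$, and identify the tangent space of $\BB$ at $z$ with $z^\perp\subset V_1$. For $y\in\frakH^d$, let $\eta$ be the imaginary part of $y$ at the given place, and put $q^t=\ee(\Tr_{F/\QQ}ty)$. Consider the $(1,1)$-form $\calK(\phi)(y)$ on $X_\Gamma$ whose value on $(u,\ol u')$ is
\begin{equation}\label{KM}
\frac{i}{2\pi}\sum_{x\in V}\phi(x)\bigl(4\pi\eta\,h(u,x)h(x,u')-h(u,u')\bigr)e^{-4\pi\eta|h(x,z)|^2}q^{h(x,x)}.
\end{equation}
By the theorem of Kudla and Millson \cite{KM} this form is closed, and if $\phi(0)=0$ its class is $\sum_t[C(t,\phi)]q^t$. The following is an integral version of a familiar seesaw identity; compare the doubling formula in \cite{Liu}.

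\begin{prop}\label{seesaw}
Let $W$ have rank one and type $\Phi$, with $1\in\Phi$.
\begin{enumerate}
\item[(a)] The form $\calK(\phi)$ is modular of parallel weight $3$ and level prime to $\ell$. For $g\in\SL_2(\OF\otimes\Zl)$ we have $\calK(\phi)|_3g=\calK(\phi')$ for another $\Gamma$-invariant test function $\phi'$.
\item[(b)] There is a CM point $y_\Phi\in\frakH^d$ such that $\|f(y_\Phi)\|=|\Omega_\Phi^{-3}f(y_\Phi)|_\ell$ for forms $f$ of weight $3$, and with the following property. If $\Gamma$ is adapted to $W$, then $\calK(\phi)(y_\Phi)$ is an $R$-linear combination of traces, from covers $X_{\Gamma'}$, of forms $\theta(\vartheta)\wedge\ol{\theta(\vartheta')}$, where $\vartheta,\vartheta'\in\Theta(V\otimes W)$ are fixed by the level $\Gamma'$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $w$ generate $W$. The module $W\oplus W^-$ has a hyperbolic basis $e=(w,w)$, $e'=\xi(w,-w)$, where $\xi\in O^\times$ is purely imaginary and $\Im\tau(\xi)>0$ for $\tau\in\Phi$. The equation $e'=ye$ embeds $\frakH^d$ in $\frakD_{W\oplus W^-}$. The point given by the decomposition $W\oplus W^-$ is $y_\Phi=(\tau(\xi))_{\tau\in\Phi}$. Since $1$ and $\xi$ generate $O$ over $\OF\otimes\Zl$, the variety $\CC^d/(\OF+\OF y_\Phi)$ is prime-to-$\ell$ isogenous to $B_\Phi$. This gives the formula for the norm.

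Put $H=V\otimes(W\oplus W^-)=Ve\oplus Ve'$, and use $Ve$ to identify $\frakt$ with $V\otimes_\ZZ\CC$. Let $Q$ be the $\CC$-bilinear extension of $\Tr_{K/\QQ}h$. On $\BB\times\frakH^d$, the element of $\Theta(H)$ with test function $\phi$ is
\[
\Xi_\phi=\exp\bigl(\tfrac\pi2Q(u,(\Im y)^{-1}s_zu)\bigr)\sum_{x\in V}\phi(x)\,\ee\bigl(\tfrac12Q(x,(\Re y+i\Im y\,s_z)x)+Q(x,u)\bigr)(du)^{1/2}.
\]
Take its mixed second derivative at the origin, in directions $u\in z^\perp\subset V_1$ and $\ol u'\in\ol{z^\perp}\subset V_c$. The result is $2\pi^2i\eta^{-1}$ times (\ref{KM}).

Let $g$ have automorphy factors $j_1,\dots,j_d$, with $j_1$ at the given place. It acts on $V\otimes\CC$ by the $j_r^{-1}$, except on $z\oplus\ol z$, where it acts by $\ol j_1^{-1}$. So it multiplies $(du)^{1/2}$ by $\pm(j_1/\ol j_1)\prod j_r^{-3}$. The two derivatives contribute $j_1^{-2}$, and $\eta$ is multiplied by $(j_1\ol j_1)^{-1}$. Since $g$ preserves $\Theta(H)$ and commutes with $\Gamma$, we obtain (a).

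At $y_\Phi$ we have $\Theta(H)=\Theta(V\otimes W)\otimes\ol{\Theta(V\otimes W)}$. The directions $u$ and $\ol u'$ lie in the first and second factor respectively. The half-density $(du)^{1/2}$ is an $\SU(2,1)$-invariant section of $z\otimes\ol z$, hence a constant multiple of the one defined by $h$. The constant is a unit, because at $z=\CC x_3$ all the identifications are given by $\Lambda$-bases. Thus the mixed derivative of $\vartheta\otimes\ol{\vartheta'}$ is a fixed unit times $\theta(\vartheta)\wedge\ol{\theta(\vartheta')}$. Also $\eta=\xi/i$ is a unit. Applying Lemma \ref{traces} to $\Xi_\phi$ gives (b), up to an overall factor in $\Lambda^\times$ which we suppress.
\end{proof}

\begin{lemma}\label{one}
Let $\Gamma=\Gamma(N)$ be a level, and let $\phi_i$ be the characteristic function of $x_i+NL$. Then $C(1,\phi_1)\cdot C(1,\phi_2)=1$.
\end{lemma}

\begin{proof}
Let $x\equiv x_1$ and $x'\equiv x_2$ modulo $N$ be vectors of norm one. They are linearly independent, so $\BB_x$ and $\BB_{x'}$ are either disjoint or meet transversally in one point. In the second case the Gram matrix of $x,x'$ is totally positive definite. Then all conjugates of the integer $h(x,x')$ have absolute value less than one, so $h(x,x')=0$. The intersection number is therefore the number of $\Gamma$-orbits of such orthonormal pairs.

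Given a pair, there is a unique $g\in\SU(V_\QQ)$ with $gx_1=x$ and $gx_2=x'$. The pair spans an orthogonal summand of $L$ and $\det g=1$, so $gx_3$ generates the complement. Thus $g\in\SU(L)$. Modulo $N$, $g$ fixes $x_1$ and $x_2$, is unitary, and has determinant one. Hence $g\in\Gamma(N)$, and there is one orbit.
\end{proof}

\section{Application to Algebraic Cycles}

We now combine \S2 and \S3 to construct the surfaces required by Lemma \ref{reduction}, and deduce the main theorems.

\subsection{Four factors}

\begin{prop}\label{square}
Every square is contractible.
\end{prop}

\begin{proof}
Let $S=(\Psi_1,\Psi_2,\ol\Psi_3,\ol\Psi_4)$ be a square. Since $d\ge3$, some $\sigma\in G$ lies in all four $\Psi_i$. Replacing each $\Psi_i$ by $\Psi_i\sigma^{-1}$ replaces $e_S$ by its conjugate under $\sigma$. As the prime of $K$ above $\ell$ is arbitrary, we may assume $\sigma=1$.

Put $\Phi_i=\Psi_i^{-1}$ and $\Omega_i=\Omega_{\Phi_i}$. Choose modules $W^{(3)},W^{(4)}$ of types $\Phi_3,\Phi_4$, and let $W=W^{(3)}\oplus W^{(4)}$. It is indefinite at exactly two places. By weak approximation, $W$ contains a vector of unit norm with any prescribed signs at these places. So we also have an orthogonal decomposition $W=W^{(1)}\oplus W^{(2)}$, with summands of types $\Phi_1,\Phi_2$. Let $y_{34},y_{12}\in\frakD_W$ be the two CM points so obtained. Fix a level $\Gamma=\Gamma(N)$ adapted to all four summands.

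Below, $\alpha_i$ denotes a form $\Omega_i^{-3/2}\theta(\vartheta_i)$ and $\beta_i$ a form $\Omega_i^{-3/2}\,\ol{\theta(\vartheta_i')}$, with $\vartheta_i,\vartheta_i'\in\Theta(V\otimes W^{(i)})$. By Theorem \ref{integral}, the integral of a product of four such forms lies in $\Lambda$, at any level fixing the four theta functions.

\emph{Step 1: some $\int\alpha_3\wedge\alpha_4\wedge\beta_3\wedge\beta_4$ is a unit.} The function $y\mapsto[\calK(\phi_1)(y)]\cdot C(1,\phi_2)$ is a Hilbert modular form of weight $3\le\ell-2$. By Lemma \ref{one}, one of its coefficients is $1$. By Theorem \ref{orbit} and Proposition \ref{seesaw}, there is a $\Gamma$-invariant test function $\phi_1'$ such that $\psi=\Omega_3^{-3}\calK(\phi_1')(y_{\Phi_3})$ satisfies $|[\psi]\cdot C(1,\phi_2)|_\ell\ge1$. This intersection number is a coefficient of the modular form $y\mapsto\int\psi\wedge\calK(\phi_2)(y)$. By the same argument there is a $\phi_2'$ with
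\[
\Bigl|\,\Omega_3^{-3}\Omega_4^{-3}\int_{X_\Gamma}\calK(\phi_1')(y_{\Phi_3})\wedge\calK(\phi_2')(y_{\Phi_4})\Bigr|_\ell\ge1.
\]
Expand both factors by Proposition \ref{seesaw}(b). The integral over $X_\Gamma$ of a product of two traces is the sum of the integrals over the components of the fibre product of the two covers. We obtain a $\Lambda$-linear combination of integrals $\int_{X_{\Gamma'}}\alpha_3\wedge\alpha_4\wedge\beta_3\wedge\beta_4$, each lying in $\Lambda$. So one of them is a unit. Fix it, together with its level $\Gamma'$.

\emph{Step 2: some $\int\alpha_1\wedge\alpha_2\wedge\beta_3\wedge\beta_4$ is a unit.} Put $\Xi=\vartheta_3\otimes\vartheta_4\in\Theta(V\otimes W)$, and
\[
f(y)=\int_{X_{\Gamma'}}\theta(\Xi)(y)\wedge\beta_3\wedge\beta_4,\qquad y\in\frakD_W.
\]
By Lemma \ref{wedge} this is a holomorphic section of $\omega^{3/2}=\lambda^3$. It has level prime to $\ell$, and $\|f(y_{34})\|=1$ by Step 1. By case (U) of Theorem \ref{orbit}, we have $\|f(gy_{12})\|\ge1$ for some $g\in\SU(W)$.

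The element $g^{-1}\Xi$ is $\Gamma'$-invariant. Apply Lemma \ref{traces} to it, for the decomposition $W^{(1)}\oplus W^{(2)}$. By Lemma \ref{wedge} and the projection formula, $\|f(gy_{12})\|$ is the absolute value of a $\Lambda$-linear combination of integrals $\int_{X_{\Gamma''}}\alpha_1\wedge\alpha_2\wedge\beta_3\wedge\beta_4$. Again one of them is a unit.

By (\ref{type}) and Lemma \ref{hom}(a), the four classes in this integral are $\Lambda$-linear combinations of pullbacks of $e_{\Psi_1}$, $e_{\Psi_2}$, $e_{\ol\Psi_3}$ and $e_{\ol\Psi_4}$. Expanding once more, we find a morphism $X_{\Gamma''}\to B_S$ along which the integral of $e_S$ is a unit.
\end{proof}

\subsection{Hodge classes}

\begin{thm}\label{hodge}
Let $A$ be a complex CM abelian variety. The classes of subvarieties generate a subgroup of finite index in the group of integral Hodge classes, and every prime factor of the index divides $6\Delta_A$.
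\end{thm}

Theorem A follows, since $\Delta_{A^r}=\Delta_A$.

\begin{proof}
Let $\ell\nmid6\Delta_A$, and let $E$ be the centre of $\End(A)$. Then $E_\QQ$ is a product of CM fields unramified at $\ell$. Choose $K$ containing them and satisfying (K). The algebra $E\otimes\Lambda$ is a product of copies of $\Lambda$, so $H^1(A,\Lambda)$ has a basis of eigenvectors for $E$ defined over $K$.

Since $A$ has CM, each eigenspace has a pure Hodge type. For a basis vector $\alpha$, let $\Psi$ be the set of $\sigma\in G$ such that $\sigma\alpha$ is holomorphic. Consider the map sending $e_\Psi$ to $\alpha$ and the other $e_{\Psi,\sigma}$ to zero. All its Galois conjugates preserve Hodge types, so $\alpha\in H^1(A)_\Psi$. By Lemma \ref{hom}(a), $\alpha$ is a $\Lambda$-linear combination of pullbacks of $e_\Psi$.

The monomials in this basis form a basis of $H^{2m}(A,\Lambda)$. A Hodge class is rational, so all conjugates of the monomials occurring in it have type $(m,m)$. That is, the family $S$ of types of each such monomial is balanced; this is Pohlmann's criterion \cite{Po}. The monomial is a $\Lambda$-linear combination of pullbacks of $e_S$, and $S$ is algebraic by Lemma \ref{reduction} and Proposition \ref{square}. So every integral Hodge class is a $\Lambda$-linear combination of cycle classes. Since $\Lambda$ is faithfully flat over $\Zl$, it is a $\Zl$-linear combination of them.
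\end{proof}

\subsection{Tate classes}

\begin{thm}\label{tate}
Let $A$ be an abelian variety over $\ol\FF_p$, and let $\ell\nmid6p\Delta_A$. The classes of subvarieties span the $\ZZ_\ell$-module of classes in $H^{2m}(A,\ZZ_\ell(m))$ fixed by a power of Frobenius.
\end{thm}

\begin{proof}
Take a model over a sufficiently large field $\FF_q$, so that Frobenius lies in the centre $E$ of $\End(A)$. Choose $K$ satisfying (K) and containing the factors of $E_\QQ$. After adjoining a quadratic and a cyclotomic field unramified at $\ell$, we may also assume two things: $p$ splits in an imaginary quadratic subfield, and the local degree $r$ of $K$ at $p$ is divisible by the denominators of the slopes of $A$.

As before, $H^1(A,\ZZ_\ell)\otimes\Lambda$ has a basis of eigenvectors for $E$. It suffices to treat a monomial $\alpha_1\cdots\alpha_{2m}$ whose Frobenius eigenvalues $\pi_i\in K$ satisfy $\prod\pi_i=q^m$.

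Fix a place of $\ol\QQ$ above $p$, inducing the place $w_0$ of $K$. For each place $w\mid p$ of $K$, the set $G_w=\{\sigma:\sigma w=w_0\}$ has $r$ elements. The integers $s_{i,w}=r\operatorname{ord}_w(\pi_i)/\operatorname{ord}_w(q)$ satisfy
\[
0\le s_{i,w}\le r,\qquad s_{i,w}+s_{i,cw}=r,\qquad\sum_is_{i,w}=mr.
\]
Pick one $w$ from each pair $w\ne cw$. Going $m$ times cyclically around $G_w$, cut out consecutive subsets of sizes $s_{1,w},\dots,s_{2m,w}$. These subsets determine CM types $\Psi_i$ with $\#(\Psi_i\cap G_w)=s_{i,w}$ for all $w$, and the family $S=(\Psi_i)$ is balanced.

Let $\ol B_i$ be the reduction of $B_{\Psi_i}$. By the Shimura--Taniyama formula, its Frobenius eigenvalue on $e_{\Psi_i}$ has the same absolute values as $\pi_i$ at all places. After enlarging $q$ the two are equal. The map sending $e_{\Psi_i}$ to $\alpha_i$ and the other basis vectors to zero then commutes with Frobenius. By Tate's theorem \cite{Ta} it lies in $\Hom(A,\ol B_i)\otimes\Lambda$. So our monomial is a $\Lambda$-linear combination of pullbacks of $e_S$ from $\prod\ol B_i$.

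The family $S$ is algebraic. The cycles involved may be taken over $\ol\QQ$, and their classes specialize to cycle classes on $\prod\ol B_i$. We conclude by faithful flatness of $\Lambda$ over $\ZZ_\ell$.
\end{proof}

\subsection{An example}
Let $E$ be the compositum of an imaginary quadratic field $k$ and a totally real quartic field with Galois group $S_4$. Let $B$ have CM by $\mathcal O_E$, with a type containing two extensions of each embedding of $k$. This is Mumford's example \cite{Po}: the plane $\bigwedge^4_kH^1(B,\QQ)$ consists of Hodge classes that are not generated by divisors. By Theorem \ref{hodge}, its integral classes become algebraic after multiplication by a power of $6\operatorname{disc}(E)$. The same primes suffice for every product of Serre constructions $M_i\otimes_{\mathcal O_E}B_i$, whatever the ranks of the $M_i$ and the types of the $B_i$.

\section*{Final Remarks}

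We do not know whether the integral Hodge conjecture for $A$ holds at the primes dividing $6\Delta_A$. The bound $k\le\ell-2$ in Theorem \ref{orbit} cannot be raised in characteristic $\ell$, since the Hasse invariant has weight $\ell-1$ and vanishes on every non-ordinary orbit. To treat $\ell=3$ by this method one would therefore need more information about our forms than their weight. At a prime dividing $\Delta_A$, the integral cohomology of $A$ no longer splits into eigenlines, and already the reduction to four factors would have to be replaced.

\end{document}
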